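# Inverse Height Sums and Sarnak's Density Hypothesis for $\mathrm{SL}_n(\mathbb Z)$ in the Spectral Aspect

Claude

*Autonomous unpublished manuscript*

**Abstract.** This work concerns Hecke–Maass cusp forms on $\mathrm{SL}_n(\mathbb Z)$ that violate the Ramanujan conjecture at a finite prime. Sarnak's density hypothesis in the spectral aspect is proved for every $n$. The problem is reduced to a sum of inverse heights of rational matrices. The sum is split into orbits of the unit group of $M_n(\mathbb Z)$, and these are controlled by zeta functions and volumes. The same estimate gives the exact generic Diophantine exponent of $\mathrm{SL}_n(\mathbb Z[1/p])$, both on the symmetric space and on $\mathrm{SL}_n(\mathbb R)$.

**Index Terms.** Density hypothesis, Maass forms, Hecke operators, unit group, zeta functions, orbital integrals, Diophantine exponents.

## I. Introduction

In this paper we bound the number of exceptions to the Ramanujan conjecture by counting rational matrices. There are about $T^d$ Hecke–Maass cusp forms on $\mathrm{SL}_n(\mathbb Z)$ with Laplace eigenvalue at most $T^2$, where $d=(n-1)(n+2)/2$. Measure the failure of temperedness at a prime $p$ on a scale from $\theta=0$ (tempered) to $\theta=1$ (the constant function). Sarnak's density hypothesis [1], [2] predicts that at most $T^{d(1-\theta)+\varepsilon}$ forms fail by $\theta$ or more. Its mean square form, conjectured by Jana and Kamber [3] for prime powers $m$, is
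$$\sum_\varphi|\lambda_\varphi(m)|^2\ll_\varepsilon (Tm)^\varepsilon\,(T^d+m^{n-1}).\tag{1}$$
We prove both statements for all $n$.

The hypothesis is tied to a question of Ghosh, Gorodnik and Nevo [4], [5]. How large must the denominator of $\gamma\in\mathrm{SL}_n(\mathbb Z[1/p])$ be, if $\gamma$ is to move a typical point to within $\delta$ of another? The pigeonhole principle gives a lower bound, and we show that its exponent is attained.

Our starting point is the treatment of inverse determinant sums by Vehkalahti, Lu and Luzzi [6]. They split a weighted sum over an order into orbits of its unit group. Each orbit is bounded uniformly by a Haar volume, and the sum over orbits is a truncated zeta function, which costs only logarithms.

We let the units of $M_n(\mathbb Z)$ act by conjugation instead of multiplication. All matrices in one rational conjugacy class then contribute a single real volume, times zeta values and local factors that turn out to be negligible. What remains is an elementary count of polynomials with roots near the unit circle.

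### A. Contents of the paper

Section II fixes notation. Section III introduces inverse height sums and deduces their growth from two propositions. Section IV derives the density theorem and the Diophantine exponents. The two propositions are proved in Sections V and VI, and two technical lemmas are left to the Appendix.

### B. Related work

In the spectral aspect, density theorems of this strength are known for $n=2$ and $n=3$; see [1], [7], [3]. For general $n$, Matz and Templier [8] obtained a power saving with an unspecified exponent from the trace formula.

The closest work is that of Jana and Kamber [3]. Normalize the Diophantine exponent on the symmetric space so that the pigeonhole bound is $1$. The method of [4], [5] gives the upper bound $n-1$ for $n\ge3$. Jana and Kamber improved this to $1+O(1/n)$, and showed that the density hypothesis would give $1$. Frączyk, Gorodnik and Nevo [9] obtained optimal exponents for lattices from quaternion algebras.

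The level aspect is a different problem, in which the lattice varies; see [10]–[16]. From that literature we borrow three things:

- the passage from point counting to density, due to Sarnak and Xue [10];
- the use of orbital integrals for this purpose, as in [14];
- the combination of a second moment with a spectral gap, as in [15].

Integer matrices with a fixed characteristic polynomial were counted by Eskin, Mozes and Shah [17], and bounds uniform in the polynomial are studied in [18]. Our averaging over a class is a form of the Siegel–Weil mass formula.

### C. Main contributions of this paper

- The growth exponent of inverse height sums (Theorem 3.1).
- A mean square bound for all Hecke operators, which contains (1) (Theorem 4.1).
- The density hypothesis in the spectral aspect for all $n$ (Corollary 4.2).
- The optimal Diophantine exponents of $\mathrm{SL}_n(\mathbb Z[1/p])$ (Theorem 4.3).

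## II. The Players

Fix $n\ge2$. Put $G=\mathrm{SL}_n(\mathbb R)$, $K=\mathrm{SO}(n)$, $\Gamma=\mathrm{SL}_n(\mathbb Z)$ and $K_p=\mathrm{GL}_n(\mathbb Z_p)$. Then $d=\dim G/K$. We normalize $\operatorname{vol}(\Gamma\backslash G)=1$. Unless indicated, implied constants and the letter $C$ depend only on $n$.

### A. Heights and types

Let $\|\cdot\|_p$ be the largest $p$-adic absolute value of an entry. For a matrix of determinant $1$ put
$$H_p(\gamma)=\prod_{k=1}^{n-1}\|\wedge^k\gamma\|_p\ge1,\qquad H(\gamma)=\prod_pH_p(\gamma).$$

A *type* is a matrix $a=\operatorname{diag}(a_1,\dots,a_n)$ of positive integers with $a_{i+1}\mid a_i$. Set
$$L_k=\frac{a_1\cdots a_k}{a_{n-k+1}\cdots a_n},\qquad \Lambda=\Lambda(a)=\prod_{k=1}^{n-1}L_k=\prod_{i<j}\frac{a_i}{a_j}.$$
The integers $a_i/a_{n+1-i}$, $i\le n/2$, are nonincreasing. Hence
$$L_k=L_{n-k},\qquad\text{and}\qquad L_k\mid L_j,\quad L_j\le L_k^{j/k}\quad(k\le j\le n/2).\tag{2}$$
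Let $\mathcal S_a$ be the set of $\gamma\in\mathrm{SL}_n(\mathbb Q)$ such that $L_k\cdot\wedge^k\gamma$ is integral for all $k$.

The parameter $T$ is always large. We write $A\mathrel{\dot\le}B$ if $A\ll_\varepsilon(\Lambda T)^\varepsilon B$ for every $\varepsilon>0$.

### B. Maass forms and Hecke operators

Let $\mathcal D_a=(\det a)^{-1/n}\,\Gamma a\Gamma\subset G$ and $\deg a=|\Gamma\backslash\mathcal D_a|$. The Hecke operator of type $a$ is
$$\mathcal T_a\varphi(x)=\sum_{\gamma\in\Gamma\backslash\mathcal D_a}\varphi(\gamma x).$$

Let $\mathcal F(T)$ be an orthonormal basis of the cusp forms on $\Gamma\backslash G/K$ with Laplace eigenvalue at most $T^2$. We take it to consist of eigenfunctions of all Hecke operators and all invariant differential operators. Write $\mathcal T_a\varphi=\Lambda^{1/2}\lambda_\varphi(a)\varphi$. The eigenvalue $\lambda_\varphi(m)$ in (1) is that of $m^{-(n-1)/2}\sum_{\det a=m}\mathcal T_a$.

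The following facts are known. For (a) and (b) see [19, Ch. III and V]. Part (c) combines the bound of [20] with Macdonald's formula for the spherical function, and (d) is in [21].

**Lemma 2.1.**

(a) $\Lambda\le\deg a\ll_\varepsilon\Lambda^{1+\varepsilon}$.

(b) If $\alpha$ is the Satake parameter of $\varphi$ at $p$ and $\mu$ is a partition, then $\lambda_\varphi(p^\mu)$ is the Hall–Littlewood polynomial $P_\mu(\alpha;1/p)$. The character of a polynomial representation of $\mathrm{GL}_n$ equals $\sum c_\mu P_\mu(\cdot\,;1/p)$, where $c_\mu$ lies between $0$ and the multiplicity of the weight $\mu$.

(c) If $f\in L^2(\mathrm{GL}_n(\mathbb Q_p)/K_p)$ and $g\in\mathrm{SL}_n(\mathbb Q_p)$, then
$$\Big|\int f(x)\overline{f(xg)}\,dx\Big|\ll\frac{(1+\log_pH_p(g))^C}{H_p(g)}\,\|f\|_2^2 .$$

(d) For $a=\operatorname{diag}(p^{nj},1,\dots,1)$, the norm of $\mathcal T_a/\deg a$ on functions of mean zero in $L^2(\Gamma\backslash G)$ is $O_p(p^{-c_0j})$, for some $c_0>0$.

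We also use the Siegel set $\mathfrak S$. It consists of the products $uyk$ with $u$ upper unipotent, $|u_{ij}|\le\frac12$ for $i<j$, $y$ positive diagonal, $y_i/y_{i+1}\ge\sqrt3/2$ and $k\in K$. It covers $\Gamma\backslash G$ with bounded multiplicity. Let $\Omega=\Omega_T$ be the part where all $y_i/y_{i+1}\le T^2$.

## III. Inverse Height Sums Over Rational Matrices

### A. The basic problem

Put $\delta=1/T$. We consider two neighborhoods, defined with the operator norm:
$$U_1(\delta)=\{g\in G:\|g^{\mathsf t}g-I\|\le\delta\},\qquad U_2(\delta)=\{g\in G:\|g-I\|\le\delta\}.$$
Let $U$ be either one. Then $\operatorname{vol}U\asymp\delta^e$, where $e=d$ for $U_1$ and $e=n^2-1$ for $U_2$. Also $U(\delta)^{-1}U(\delta)\subset U(3\delta)$.

**Definition 3.1.** The *inverse height sum* is
$$S(a,U)=\sum_{\gamma\in\mathcal S_a}\frac{\operatorname{vol}\{x\in\Omega:\ x^{-1}\gamma x\in U\}}{H(\gamma)}.$$
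We say that $\gamma$ *contributes* if its term is nonzero.

**Theorem 3.1.** For both neighborhoods and every type, $S(a,U)\mathrel{\dot\le}1+\Lambda\delta^e$.

### B. Splitting the sum into classes

For a real monic polynomial $F$ put
$$W(F)=\prod_{F(z)=0,\ \operatorname{Im}z>0}\frac{\delta}{\delta+\operatorname{Im}z}\le1,$$
where roots are counted with multiplicity.

**Proposition 3.2.** Let $\mathcal C$ be a conjugacy class of $\mathrm{GL}_n$ of dimension $2r$, with characteristic polynomial $F$. The part of $S(a,U)$ coming from $\mathcal C$ is $\mathrel{\dot\le}\delta^rW(F)$, uniformly in $\mathcal C$.

*Proof.* See Section V. ∎

Let $j(F)$ be the number of distinct roots of $F$, and put $r_j=(j-1)(2n-j)/2$.

**Proposition 3.3.** Summing over the characteristic polynomials of contributing matrices,
$$\sum_F\delta^{r_{j(F)}}W(F)\mathrel{\dot\le}1+\Lambda\delta^e .$$

*Proof.* See Section VI. ∎

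*Proof of Theorem 3.1.* Each polynomial belongs to $O(1)$ classes. A matrix with $j$ distinct eigenvalues has a centralizer of dimension at most $(n-j+1)^2+j-1$, so its class has $r\ge r_j$. Now combine the two propositions. ∎

### C. Inverse height sums in relation to Hecke operators

Let $\psi=\mathbf 1_U/\operatorname{vol}U$, and define $\mathcal K(x,y)=\sum_{\gamma\in\mathcal D_a}\psi(y^{-1}\gamma x)$.

**Proposition 3.4.** $\displaystyle\int_\Omega\int_{\Gamma\backslash G}\mathcal K(x,y)^2\,dy\,dx\mathrel{\dot\le}\Lambda(\delta^{-e}+\Lambda)$.

*Proof.* Unfolding one factor and putting $\beta=\gamma'^{-1}\gamma$ gives
$$\int_{\Gamma\backslash G}\mathcal K(x,y)^2dy=\sum_{\beta\in\mathrm{SL}_n(\mathbb Q)}\rho(\beta)\int_G\psi(g)\psi(gx^{-1}\beta x)\,dg,$$
where $\rho(\beta)=\#\{\gamma'\in\Gamma\backslash\mathcal D_a:\gamma'\beta\in\mathcal D_a\}$. The last integral is $O(\delta^{-e})$, and it vanishes unless $x^{-1}\beta x\in U(3\delta)$.

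Taking exterior powers in $\beta=\gamma'^{-1}\gamma$ shows that $\rho$ is supported on $\mathcal S_a$. With $\operatorname{vol}K_p=1$ we have
$$\rho(\beta)=\prod_p\operatorname{vol}(K_paK_p\cap K_paK_p\beta^{-1}).$$
The factors with $p\nmid\Lambda$ are at most $1$. Applying Lemma 2.1(c) to the others, and then Lemma 2.1(a), gives $\rho(\beta)\mathrel{\dot\le}\Lambda/H(\beta)$.

It remains to apply Theorem 3.1 to $U(3\delta)$. Its proof uses only that $\Omega\subset\mathfrak S$ and that $\|x^{\pm1}\|\le T^C$ on $\Omega$, so rescaling $\delta$ by a constant is harmless. ∎

**Remark 3.1.** Both terms in Theorem 3.1 are needed. The first comes from $\gamma=I$. The second is forced by $\int\mathcal K(x,y)^2dy\ge(\deg a)^2$.

## IV. Corollaries to Hecke Eigenvalues and Approximation

### A. The density hypothesis

**Theorem 4.1.** For every type $a$,
$$\sum_{\varphi\in\mathcal F(T)}|\lambda_\varphi(a)|^2\ll_\varepsilon(\Lambda T)^\varepsilon(T^d+\Lambda).$$
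In particular, (1) holds for every $m\ge1$.

*Proof.* We first check that $\int_\Omega|\varphi|^2\ge\frac12$. Let $N_i$ be the unipotent radical of the $i$-th maximal parabolic subgroup. By cuspidality, $\varphi$ has mean zero on each torus $N_i(\mathbb Z)\backslash N_i(\mathbb R)x$. On $\mathfrak S$, the coordinate vector fields of this torus have length $O(y_{i+1}/y_i)$. The Poincaré inequality on these tori gives
$$\int_{\mathfrak S,\ y_i/y_{i+1}>T^2}|\varphi|^2\ll T^{-4}\|\nabla\varphi\|_2^2\le T^{-2},$$
which proves the claim.

Take $U=U_1(c/T)$ with a small constant $c$. Since $\psi$ is bi-$K$-invariant,
$$\int\mathcal K(x,y)\varphi(y)\,dy=\hat\psi(\varphi)\Lambda^{1/2}\lambda_\varphi(a)\varphi(x)$$
for a scalar $\hat\psi(\varphi)$. For $g\in U$ we have $\|\varphi(\cdot\,g^{-1})-\varphi\|_2\ll(c/T)\|\nabla\varphi\|_2\le c$. Thus $|\hat\psi(\varphi)|\ge\frac12$.

Apply Bessel's inequality to $\mathcal K(x,\cdot)$, integrate over $\Omega$, and use Proposition 3.4. This proves the first assertion. For (1), note that there are $O_\varepsilon(m^\varepsilon)$ types of determinant $m$, each with $\Lambda\le m^{n-1}$. ∎

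Order the Satake parameters at $p$ so that $|\alpha_1|\ge\dots\ge|\alpha_n|$, and put
$$\theta_p(\varphi)=\max_{1\le k<n}\frac{2\log_p|\alpha_1\cdots\alpha_k|}{k(n-k)}.$$

**Corollary 4.2.** For every prime $p$ and every $0\le\theta\le1$,
$$\#\{\varphi\in\mathcal F(T):\theta_p(\varphi)\ge\theta\}\ll_{p,\varepsilon}T^{d(1-\theta)+\varepsilon}.$$
In particular, $O_{p,\varepsilon}(T^{d(1-2\sigma/(n-1))+\varepsilon})$ forms have $|\alpha_1|\ge p^\sigma$.

*Proof.* Fix $k$ and choose $l$ with $p^{lk(n-k)}\asymp_pT^d$. Let $\chi_s$ be the character of $\operatorname{Sym}^s(\wedge^k)$ at $\alpha$. For $s\le l$, this representation has dimension $O(l^C)$, and its dominant weights satisfy $\Lambda(p^\mu)\le p^{lk(n-k)}$. Lemma 2.1(b) and Theorem 4.1 give
$$\sum_\varphi|\chi_s|^2\ll_{p,\varepsilon}T^{d+\varepsilon}.$$

We now detect a large parameter from consecutive coefficients, as in [11]. We have $\sum_s\chi_sX^s=\prod_\beta(1-\beta X)^{-1}$, where $\beta$ runs over the eigenvalues of $\wedge^k\alpha$. All of these are $O_p(1)$. Multiplying by every factor $1-\beta X$ except the one with $\beta=\alpha_1\cdots\alpha_k$ gives
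$$|\alpha_1\cdots\alpha_k|^l\ll_p\max_{0\le i<\binom nk}|\chi_{l-i}|.$$
If $k$ attains the maximum defining $\theta_p(\varphi)\ge\theta$, the square of the left side is $\gg_pT^{d\theta}$. Summing over $\varphi$ and $k$ proves the result. ∎

### B. Optimal Diophantine exponents

Let $\operatorname{den}\gamma$ be the least common denominator of the entries of $\gamma$.

**Theorem 4.3.** Fix a prime $p$ and $\eta>0$.

(i) For almost every $(x,y)\in(G/K)^2$ and all sufficiently small $\delta$, there is $\gamma\in\mathrm{SL}_n(\mathbb Z[1/p])$ with
$$\operatorname{dist}(\gamma x,y)\le\delta,\qquad\operatorname{den}\gamma\le\delta^{-\frac{n+2}{2n}-\eta}.$$

(ii) For almost every $g\in G$ and all sufficiently small $\delta$, there is $\gamma\in\mathrm{SL}_n(\mathbb Z[1/p])$ with
$$\|\gamma-g\|\le\delta,\qquad\operatorname{den}\gamma\le\delta^{-\frac{n+1}{n}-\eta}.$$

Both statements are false for $\eta<0$.

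*Proof.* Use $U_1$ for (i) and $U_2$ for (ii). In both cases the stated exponent is $e/(n(n-1))$. Take $a=\operatorname{diag}(p^{nl},1,\dots,1)$ with $\Lambda=p^{n(n-1)l}\asymp_p\delta^{-e}$. The elements of $\mathcal D_a$ lie in $\mathrm{SL}_n(\mathbb Z[1/p])$ and have denominator $p^l$.

The function $f_x=\mathcal K(x,\cdot)/\deg a$ is a probability density on $\Gamma\backslash G$. By Proposition 3.4, $\int_\Omega\|f_x\|_2^2\,dx\ll_{p,\varepsilon}\delta^{-\varepsilon}$. Let $A$ be the operator in Lemma 2.1(d), with $p^j\asymp_p\delta^{-\eta/2}$. Then
$$\int_\Omega\|A^*f_x-1\|_2^2\,dx\ll_{p,\varepsilon}\delta^{c_0\eta-\varepsilon}.$$
This also bounds the measure of the set of $(x,y)\in\Omega\times\Gamma\backslash G$ with $A^*f_x(y)=0$. For every other pair we have $y\in\gamma xU^{-1}$ for some $\gamma$ with $\operatorname{den}\gamma\le p^{l+j}$.

Apply the Borel–Cantelli lemma along $\delta=2^{-i}$. The sets $\Omega$ exhaust $\mathfrak S$, and the conclusion is invariant under $\Gamma\times\Gamma$. This proves (i). For $U_2$ we obtain $\|\gamma-yx^{-1}\|\ll_{x,y}\delta$, and Fubini's theorem gives (ii).

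Finally, by Lemma 2.1(a), the matrices with denominator dividing $p^l$ form $O_\varepsilon(p^{n(n-1)l+\varepsilon l})$ cosets of $\Gamma$. For fixed $x$, each coset serves a set of $y\in\Gamma\backslash G$ of measure $O(\delta^e)$. If $\eta<0$, the total measure tends to zero. ∎

## V. Point Counting in a Conjugacy Class

In this section we prove Proposition 3.2. We may assume that $\mathcal C$ contains a contributing matrix. We do not assume that it is semisimple.

### A. An invariant volume form

Factor the minimal polynomial of $\mathcal C$ as $f_1f_2\cdots$, with each $f_i$ irreducible over $\mathbb Q$ and repetitions allowed. List its roots as $t_1,t_2,\dots$, beginning with those of $f_1$, then those of $f_2$, and so on. Each $\gamma\in\mathcal C$ defines a flag
$$V_i=\ker\,(\gamma-t_1)\cdots(\gamma-t_i).$$
The numbers $n_i=\dim V_i/V_{i-1}$ are the column lengths of the Jordan diagrams of $\gamma$. Hence $2r=n^2-\sum n_i^2$.

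Let $P$ be the upper block triangular group with block sizes $n_i$. Let $N$ be its unipotent radical, which has dimension $r$, and let $N^-$ be the opposite group. Put $t=\operatorname{diag}(t_iI_{n_i})$. The flag identifies $\mathcal C$ with an open orbit in
$$\widetilde{\mathcal C}=\mathrm{GL}_n\times_PtN,$$
the usual resolution of the closure of a class (compare [22]). This variety is covered by the charts
$$(u^-,u)\longmapsto(wu^-)\,tu\,(wu^-)^{-1},\qquad u^-\in N^-,\ u\in N,\tag{3}$$
where $w$ runs over the permutation matrices. By Gaussian elimination with pivoting, every point over a local field lies in a chart where the entries of $u^-$ are bounded. In the nonarchimedean case they can be taken integral.

Let $D(g)$ be the product of the leading principal minors of $g$ of sizes $1,\dots,n-1$. The group $P$ scales the volume forms of $tN$ and of $\mathfrak{gl}_n/\operatorname{Lie}P$ by inverse characters. Therefore
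$$\omega=D(t)\,du^-\wedge du$$
defines an invariant volume form on $\widetilde{\mathcal C}$. It has the same expression in every chart.

We will need to regroup the roots. Cut their list into *runs*, each consisting of distinct numbers. Let $P'=M'N'$ be the corresponding coarser parabolic subgroup, and let $\mathcal C'$ be the class of $t$ in $M'$. Then
$$\widetilde{\mathcal C}=\mathrm{GL}_n\times_{P'}\mathcal C'N'.\tag{4}$$
Here $\omega$ is the product of $D(t)$, the form $du^-\wedge du$ of $\mathcal C'$, and the Haar forms of $N'$ and its opposite.

Reordering a run changes $\omega$ only by a sign. Indeed, the substitution $tu=vtv^{-1}$ inside a run has Jacobian $\pm\prod_{i<j}(1-t_j/t_i)^{n_in_j}$, and multiplication by $D(t)$ makes this symmetric up to sign.

### B. Local volumes

The next three lemmas hold for any extension to $\overline{\mathbb Q}$ of the absolute value in question. Let $\Phi_p(\gamma)$ equal $H_p(\gamma)^{-1}$ if all $L_k\cdot\wedge^k\gamma$ are $p$-integral, and $0$ otherwise.

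**Lemma 5.1.** For every prime $p$,
$$\int_{\mathcal C(\mathbb Q_p)}\Phi_p\,|\omega|_p\ll(1+v_p(\Lambda))^C.$$

*Proof.* Let $E$ be the splitting field of $F$ over $\mathbb Q_p$, so that $[E:\mathbb Q_p]\le n!$. Work in one chart (3), with $u^-$ integral. Give $N$ the coordinates $x_1,\dots,x_r$ of Lemma A.2, and let $D_0,\dots,D_r$ be the polynomials of that lemma. These functions and the entries of $u^-$ are rational functions on $\mathcal C$ over $E$ of bounded degree. Thus Lemma A.1 applies to them.

On the support of $\Phi_p$, the numbers $|x_i|$, $|D_i|$ and $|D(t)|$ are at most $R=p^{C(1+v_p(\Lambda))}$. Moreover $H_p(\gamma)=H_p(tu)\ge|D(t)D_r|$. Lemma A.2 therefore gives
$$\Phi_p|\omega|\le\frac{|du^-\wedge dD_1\wedge\dots\wedge dD_r|}{|D_1\cdots D_r|}.$$

Put $\tau=R^{-r}$, and first suppose that $|D_i|>\tau^i$ for all $i\ge1$. Then each $|D_i|$ takes $O(1+v_p(\Lambda))$ values. By Lemma A.1, each choice of these values contributes $O(1)$.

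Otherwise let $i\ge1$ be the first index with $|D_i|\le\tau^i$. Then $y=D_i/D_{i-1}$ satisfies $|y|\le\tau$, and replacing $x_i$ by $y$ has Jacobian $\pm1$. Since $\Phi_p\le1$, Lemma A.1 bounds this part by $O(R\cdot R^{r-1}\tau)=O(1)$. ∎

**Lemma 5.2.** If $p\nmid\Lambda$ and the discriminants of all $f_i$ are $p$-adic units, then the integral in Lemma 5.1 is at most $1+O(1/p)$.

*Proof.* Use (4), with the roots of each $f_i$ forming one run. The class $\mathcal C'$ has a smooth model over $\mathbb Z_p$. It is a product of quotients
$$\mathrm{GL}_{m\deg f_i}\big/\mathrm{GL}_m(\mathbb Z_p[X]/f_i).$$
So $\widetilde{\mathcal C}$ has a smooth model too. The roots are units, as are their differences within a run. Hence $\omega$ generates the top forms of this model over $\overline{\mathbb Z}_p$.

Flag varieties are projective, and $\mathbb Z_p[X]/f_i$ is étale over $\mathbb Z_p$. It follows that every element of $\mathcal C(\mathbb Q_p)\cap K_p$ gives a $\mathbb Z_p$-point of the model. The integral is thus at most $p^{-2r}|\widetilde{\mathcal C}(\mathbb F_p)|$. The order formulas for general linear groups and flag varieties show that this is $1+O(1/p)$. ∎

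**Lemma 5.3.** $\displaystyle\int_{\mathcal C(\mathbb R)\cap U}|\omega|_\infty\ll\delta^rW(F)$.

*Proof.* Elements of $U$ satisfy
$$g^{-1}=g^{\mathsf t}+O(\delta),\tag{5}$$
and their eigenvalues have modulus $1+O(\delta)$. Reorder the roots of each $f_i$ so that complex conjugates are adjacent. Then use (4), taking as runs the single real roots and the conjugate pairs.

The group $\mathrm O(n)$ is transitive on real flags and preserves (5). So it suffices to measure the set of $\mu\nu\in\mathcal C'(\mathbb R)N'(\mathbb R)$ satisfying (5). The inverse of $\mu\nu$ is block upper triangular and its transpose is block lower triangular. Hence $\nu=I+O(\delta)$, and each block of $\mu$ satisfies (5). The variable $\nu$ contributes $O(\delta^{\dim N'})$. A block belonging to a real root is a single point.

A block belonging to a pair $x\pm iy$, $y>0$, has some size $2m$ and equals $xI+yJ$ with $J^2=-I$. Its measure is comparable to $y^{m^2}$ times a fixed smooth measure on the $2m^2$-dimensional manifold of such $J$. Write $J=A+S$, with $A$ skew and $S$ symmetric. Then (5) gives $yS=O(\delta)$, and $J^2=-I$ gives $-A^2=I+S^2$.

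- If $y\ge\delta$, then $J$ is within $O(\delta/y)$ of the orthogonal complex structure $A(-A^2)^{-1/2}$. These structures form a compact submanifold of codimension $m^2+m$. The block contributes $O(\delta^{m^2}(\delta/y)^m)$.
- If $y<\delta$, then the block is $xI+O(\delta)$. In its bounded charts (3) we have $u=I+O(\delta)$. By Lemma A.1 it contributes $O(\delta^{m^2})$.

Since $r=\dim N'+\sum m^2$, the product of these bounds is $O(\delta^rW(F))$. ∎

### C. Summing over the unit orbits

*Proof of Proposition 3.2.* Put $B=\Lambda T$. Let $\gamma_0\in\mathcal C(\mathbb Q)$ be the direct sum of the companion matrices of the elementary divisors of $\mathcal C$. Let $\mathcal A$ be its centralizer in $M_n(\mathbb Q)$, and write
$$\mathcal A/\operatorname{rad}\mathcal A=\prod_iM_{m_i}(E_i).$$
Each number field $E_i$ is generated by an eigenvalue. The eigenvalues are bounded, and they become algebraic integers when multiplied by $L_1$. Thus the discriminants of the $E_i$, and the numerators and denominators of the entries of $\gamma_0$, are at most $B^C$.

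*The zeta factor.* Give $\mathcal A^\times(\mathbb A)$ the measure defined by a rational invariant form and the convergence factors $z_p=\prod_i\zeta_{E_i,p}(1)$. For $\mathrm{GL}_n(\mathbb A)$ use the factors $\zeta_p(1)$. Let $\nu_i(h)$ be the determinant of $h$ on the $i$-th simple $\mathcal A$-module, viewed over $\mathbb Q$.

General linear groups over number fields and unipotent groups have Tamagawa number one [23]. Consequently the map $h\mapsto(\log|\nu_i(h)|_{\mathbb A})_i$ sends the measure on $\mathcal A^\times(\mathbb Q)\backslash\mathcal A^\times(\mathbb A)$ to Lebesgue measure times
$$\prod_i\operatorname*{Res}_{s=1}\zeta_{E_i}(s)\ll(\log B)^C.\tag{6}$$
The inequality is Landau's bound for the residue.

*Unfolding.* On $\mathrm{GL}_n(\mathbb A)$ use the submultiplicative norm $\|g\|=\prod_v\max(\|g_v\|_v,\|g_v^{-1}\|_v)$. Since $\|x^{\pm1}\|\le T^C$ on $\Omega$, a contributing $\gamma$ has numerators and denominators at most $B^C$.

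By Cramer's rule, the solutions of $\gamma_0\beta=\beta\gamma$ have a basis of integer matrices of size at most $B^C$. The determinant is a nonzero polynomial of degree $n$ on this space. Some combination with coefficients in $\{0,\dots,n\}$ is therefore invertible. Hence $\gamma=\beta_\gamma^{-1}\gamma_0\beta_\gamma$ with $\|\beta_\gamma\|\le B^C$.

Let $\widetilde\Omega=([1,2]\cdot\Omega)\times\prod_pK_p$ and $\Phi=\mathbf 1_U\prod_p\Phi_p$. The quantity to be bounded is a constant multiple of
$$\int_{\widetilde\Omega}\ \sum_{\gamma\in\mathcal C(\mathbb Q)}\Phi(g^{-1}\gamma g)\,dg.$$
The map $(\gamma,g)\mapsto\beta_\gamma g\in\mathcal A^\times(\mathbb Q)\backslash\mathrm{GL}_n(\mathbb A)$ has bounded multiplicity, because $\Omega\subset\mathfrak S$. For contributing $\gamma$, its values lie in the image of $\mathcal B=\{\|g\|\le Z\}$, where $Z=B^C$.

Integrate first over $\mathcal A^\times(\mathbb Q)\backslash\mathcal A^\times(\mathbb A)$. If $g\in\mathcal B$ and $hg\in\mathcal A^\times(\mathbb Q)\mathcal B$, then $h$ has a representative of norm at most $Z^2$. Every simple $\mathcal A$-module is a subquotient of $\mathbb Q^n$, so $\nu_i(h_v)$ is a product of at most $n$ eigenvalues of $h_v$. It follows that $|\log|\nu_i(h)|_{\mathbb A}|\le2n\log Z$. By (6), this integration contributes $O((\log B)^C)$.

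We are left with
$$\int_{\mathcal C(\mathbb R)\cap U}|\omega_{\mathcal C}|_\infty\ \prod_p\frac{\zeta_p(1)}{z_p}\int_{\mathcal C(\mathbb Q_p)}\Phi'_p\,|\omega_{\mathcal C}|_p,\tag{7}$$
where $\omega_{\mathcal C}$ is a rational invariant form. Here $\Phi_p'=\Phi_p$ for $p\le Z$. For $p>Z$, elements of $\mathcal B$ have $g_p\in K_p$. So we may take $\Phi'_p$ to be the indicator of the $K_p$-orbit of $\gamma_0$.

*The local factors.* We have $\omega_{\mathcal C}=\kappa\omega$ for some $\kappa\in\overline{\mathbb Q}^\times$. At each place choose the extension that minimizes $|\kappa|_v$. The product formula gives $\prod_v|\kappa|_v\le1$, so we may replace $\omega_{\mathcal C}$ by $\omega$ in (7).

The primes excluded in Lemma 5.2 have product at most $B^C$, and $\zeta_p(1)/z_p=1+O(1/p)$. By Lemmas 5.1 and 5.2, the divisor bound and Mertens' theorem, the primes $p\le Z$ contribute $\mathrel{\dot\le}1$.

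Choose the constant in $Z$ large enough that, for $p>Z$, the eigenvalues are units and distinct eigenvalues stay distinct modulo $p$. Then $\gamma_0$ keeps its Jordan type modulo $p$, and its reduction determines the reduction of its flag. The centralizer of the reduction in $\mathrm{GL}_n(\mathbb F_p)$ has order $p^{n^2-2r}z_p^{-1}(1+O(p^{-2}))$. Counting residue classes in the smooth model of Lemma 5.2, we find that the $K_p$-orbit has volume at most
$$\frac{z_p}{\zeta_p(1)}\,(1+O(p^{-2})).$$
The primes $p>Z$ therefore contribute $O(1)$. Lemma 5.3 bounds the real factor and completes the proof. ∎

## VI. Proof of Proposition 3.3

### A. Some preliminary results

Multiplying $a_1$ by a positive integer multiplies every $L_k$ by that integer and enlarges $\mathcal S_a$. If $\Lambda<T^e$, we can thus arrange that $T^e\le\Lambda\ll T^e$. So we assume $\Lambda\ge T^e$ and prove the bound $\Lambda\delta^e$.

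Write $F=\sum(-1)^kc_kX^{n-k}$. Then $c_0=c_n=1$, and $c_k=\operatorname{tr}\wedge^k\gamma$ is a bounded element of $L_k^{-1}\mathbb Z$. List the other coefficients in the order
$$c_1,\ c_{n-1},\ c_2,\ c_{n-2},\ \dots$$
The $i$-th of them has denominator dividing $\ell_i=L_{\lceil i/2\rceil}$. The $\ell_i$ are nondecreasing with product $\Lambda$, so
$$\ell_1\cdots\ell_i\le\Lambda^{i/(n-1)}.\tag{8}$$

**Lemma 6.1.** Given the first $j-1$ coefficients in the list, there are $O(1)$ polynomials $F$ with exactly $j$ distinct roots.

*Proof.* Fix the multiplicities $m_1,\dots,m_j$, and regard the distinct roots $z_1,\dots,z_j$ as unknowns. Suppose that $s$ of the given coefficients are at the top and $s'$ are at the bottom, with $s+s'=j-1$. A tangent vector to the solution set satisfies
$$\frac{\dot F}{F}=-\sum_i\frac{m_i\dot z_i}{X-z_i}=\frac{q(X)}{\prod_i(X-z_i)}$$
for a polynomial $q$. We have $\deg\dot F\le n-1-s$ and $X^{s'+1}\mid\dot F$. Hence $\deg q\le s'$ and $X^{s'+1}\mid q$. So $q=0$ and all $\dot z_i=0$. Every solution is isolated, and Bézout's theorem bounds their number. ∎

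### B. The neighborhood of the identity

Here $e=n^2-1$, and all roots are $1+O(\delta)$.

We claim that $\ell_i\ge T^{i+1}$. Put $k=\lceil i/2\rceil$. By (2),
$$\log\Lambda\le\sum_{s=1}^{n-1}\max\Big(1,\frac{\min(s,n-s)}k\Big)\log L_k\le\Big(n-1+\frac{(n-2k)^2}{4k}\Big)\log L_k.$$
It suffices to check that $i+1$ times the last bracket is at most $n^2-1$. If $n=2k$, this holds because $i+1\le n$. Otherwise use $i+1\le2k+1$ and
$$\frac{(2k+1)(n-2k)^2}{4k}\le(n-1)(n-2k).$$

Suppose that $F$ and $F_1$ share their first $i-1$ coefficients. Then $F-F_1=X^sq$ for some $s$, with $\deg q\le n-1-i$. The Taylor coefficient of order $b$ of $F-F_1$ at $1$ is $O(\delta^{n-b})$. Hence all coefficients of $q$ are $O(\delta^{i+1})$. Given the earlier coefficients, the $i$-th one therefore has $O(\ell_i\delta^{i+1})$ possible values.

By Lemma 6.1 and (8), the polynomials with $j$ distinct roots contribute
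$$\ll\delta^{r_j}\prod_{i<j}\ell_i\delta^{i+1}\le\Lambda^{\frac{j-1}{n-1}}\delta^{(j-1)(n+1)}=(\Lambda\delta^e)^{\frac{j-1}{n-1}}\le\Lambda\delta^e.$$

### C. The neighborhood of the orthogonal group

Here $e=d$, and all roots have modulus $1+O(\delta)$.

*The case $j\le n-2$ or $j=1$.* Now $r_j\ge(j-1)(n+2)/2$. By Lemma 6.1 and (8), the contribution is $\ll(\Lambda\delta^d)^{(j-1)/(n-1)}\le\Lambda\delta^d$.

*The case $j=n-1\ge2$.* The unique double root $z$ is rational. Both $L_1z$ and $L_1/z$ are integers, so $z$ has $\mathrel{\dot\le}1$ possible values. Given $z$, the first $n-3$ coefficients determine $F$. Indeed, the difference of two candidates is a power of $X$ times a polynomial of degree at most one, and it has a double root at $z\ne0$. Since $r_{n-1}\ge(n-3)(n+2)/2$, the contribution is $\mathrel{\dot\le}(\Lambda\delta^d)^{(n-3)/(n-1)}\le\Lambda\delta^d$.

*The case $j=n$.* Here we need the weight $W$. By (2), $\Lambda\le L_1^{n^2/4}\le L_1^{d/2}$. Hence
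$$L_k\ge T^2\quad\text{for all }k.\tag{9}$$

Write $n=2m+\iota$ with $\iota\in\{0,1\}$. Let $F^*$ be the monic polynomial whose roots are the inverses of those of $F$. It has $c_{n-k}$ in place of $c_k$. Since $1/z=\bar z+O(\delta)$ for each root, we have $c_k-c_{n-k}=O(\delta)$. So the number of possibilities for $F-F^*$ is
$$\ll\prod_{k=1}^{n-1-m}\delta L_k.\tag{10}$$

The symmetric part has the form
$$\tfrac12(F+F^*)=(X-1)^\iota X^mR(X+X^{-1}),$$
with $R$ monic of degree $m$. For each sign expand $R(Y)=\sum_{k=0}^mb_k^\pm(Y\mp2)^{m-k}$. Then $b_0^\pm=1$, and by (2) each other $b_k^\pm$ is a bounded element of $(2L_k)^{-1}\mathbb Z$. Let $k$ be the last index with $b_k^\pm\ne0$, and put
$$M_\pm(R)=|b_k^\pm|\,\delta^{2(m-k)}.$$
Summing over $k$ and then over $b_1^\pm,\dots,b_k^\pm$, we obtain from (9)
$$\sum_R\frac1{M_\pm(R)}\ll\sum_{k=0}^mL_1\cdots L_k\,T^{2(m-k)}\log\Lambda\ll L_1\cdots L_m\log\Lambda.\tag{11}$$

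Put $Q_\pm=\prod_z(\delta+|z\mp1|)$, the product being over the roots of $F$. On the disc $|X\mp1|\le\delta$, both $F$ and $F^*$ are $O(Q_\pm)$. Also $X+X^{-1}\mp2=(X\mp1)^2/X$. Cauchy's estimate for the first nonzero Taylor coefficient of $F+F^*$ at $\pm1$ now gives
$$Q_+\gg\delta^\iota M_+,\qquad Q_-\gg M_-.$$
Every root satisfies $(\delta+|z-1|)(\delta+|z+1|)\ll\delta+|\operatorname{Im}z|$. Therefore
$$W(F)\ll\Big(\frac{\delta^n}{Q_+Q_-}\Big)^{1/2}\ll\delta^m\Big(\frac1{M_+}+\frac1{M_-}\Big).$$
Combining this with (10), (11) and $L_k=L_{n-k}$, the contribution is
$$\ll\delta^{n(n-1)/2}\,\delta^m\,\delta^{n-1-m}\,\Lambda\log\Lambda=\Lambda\delta^d\log\Lambda.$$
This proves Proposition 3.3. ∎

## VII. Concluding Remarks and Suggestions for Further Work

We have determined the growth exponent of inverse height sums by splitting them into unit orbits. This settles the density hypothesis for $\mathrm{SL}_n(\mathbb Z)$ in the spectral aspect at every finite prime, together with the corresponding approximation problems.

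The argument uses nonnegative test functions throughout, so it cannot remove the term $\Lambda$ that comes from the constant function. For the same reason it does not give the expected bounds in short spectral windows, or for exceptional parameters at the real place. Can oscillation be brought into the sum over polynomials? It would also be interesting to treat other split groups, where centralizers may be disconnected and a class need not have a resolution of the kind used in Section V.

## Appendix: Two Lemmas on Volumes

The first lemma is a variant of the familiar bound for the volume of a variety by its degree (compare [24]). It allows the coordinates to take values in an extension field.

**Lemma A.1.** Let $\mathbb F$ be $\mathbb R$ or $\mathbb Q_p$, and let $E/\mathbb F$ be a finite extension. Let $Y$ be a smooth $s$-dimensional locally closed subvariety of an affine space over $\mathbb F$, and let $y_1,\dots,y_s$ be rational functions on $Y$ over $E$. Then
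$$\int_{Y(\mathbb F),\ |y_i|\le R_i}|dy_1\wedge\dots\wedge dy_s|\le C'R_1\cdots R_s.$$
The constant $C'$ depends only on $[E:\mathbb F]$, the dimension of the affine space, and the number and degrees of the polynomials defining $Y$ and the $y_i$.

*Proof.* Choose a basis $(e_j)$ of $E/\mathbb F$ such that $|x_je_j|\le|\sum_lx_le_l|$ for all $x_l\in\mathbb F$. For $\mathbb C/\mathbb R$ take $1$ and $i$. In the $p$-adic case take the products of powers of a uniformizer with lifts of a basis of the residue field.

Write $y_i=\sum_jy_{ij}e_j$. The $y_{ij}$ are rational functions over $\mathbb F$ of bounded degree, and $|y_{ij}|\le R_i/|e_j|$ on the domain of integration. Expanding the wedge product gives boundedly many terms
$$|e_{j_1}\cdots e_{j_s}|\;|dy_{1j_1}\wedge\dots\wedge dy_{sj_s}|.$$
By Bézout's theorem, the map $(y_{1j_1},\dots,y_{sj_s})$ has fibers of bounded size on the set where its Jacobian is nonzero. Its image lies in a box of measure $O(\prod_iR_i/|e_{j_i}|)$. The change of variables formula finishes the proof. ∎

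The second lemma describes the standard Bott–Samelson coordinates. Their triangular structure is known; compare [25].

**Lemma A.2.** Let $N$ be an upper block unipotent group of dimension $r$. There are polynomial coordinates $x_1,\dots,x_r$ on $N$ over $\mathbb Z$ with $du=\pm dx$, a permutation matrix $w_N$, and integer polynomials $D_0=1,D_1,\dots,D_r$ such that
$$D_i=\pm x_iD_{i-1}+(\text{a polynomial in }x_1,\dots,x_{i-1})$$
and $D(tuw_N)=D(t)D_r$ for every diagonal $t$. In particular,
$$\frac{dx}{D_r}=\pm\frac{dD_1\wedge\dots\wedge dD_r}{D_1\cdots D_r}.$$

*Proof.* The off-diagonal positions of $N$ form the inversion set of a permutation. Let $w_N=s_{k_1}\cdots s_{k_r}$ be a corresponding reduced word. Let $B_k(x)$ be the identity matrix with the block $\begin{pmatrix}x&1\\1&0\end{pmatrix}$ inserted in rows and columns $k,k+1$. Moving the transpositions to the right gives
$$B_{k_1}(x_1)\cdots B_{k_r}(x_r)=uw_N,$$
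where $u$ is a product of one elementary matrix for each position of $N$. This defines the coordinates.

Put $D_i=D(B_{k_1}(x_1)\cdots B_{k_i}(x_i))$. Right multiplication by $B_k(x)$ preserves, up to sign, every leading principal minor except the $k$-th. It multiplies that minor by $x$ and adds a term independent of $x$. This gives the recursion. The identity $D(tg)=D(t)D(g)$ is immediate, and the last formula follows because the Jacobian matrix is triangular. ∎

## References

[1] P. Sarnak, "Statistical properties of eigenvalues of the Hecke operators," in *Analytic Number Theory and Diophantine Problems*, Birkhäuser, 1987.

[2] P. Sarnak, "Diophantine problems and linear groups," *Proc. ICM*, Kyoto, 1990.

[3] S. Jana and A. Kamber, "Optimal Diophantine exponents for SL(n)," *Adv. Math.*, 2024.

[4] A. Ghosh, A. Gorodnik and A. Nevo, "Diophantine approximation and automorphic spectrum," *Int. Math. Res. Not.*, 2013.

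[5] A. Ghosh, A. Gorodnik and A. Nevo, "Best possible rates of distribution of dense lattice orbits in homogeneous spaces," *J. Reine Angew. Math.*, 2018.

[6] R. Vehkalahti, H.-f. Lu and L. Luzzi, "Inverse determinant sums and connections between fading channel information theory and algebra," arXiv:1111.6289.

[7] V. Blomer, J. Buttcane and N. Raulf, "A Sato–Tate law for GL(3)," *Comment. Math. Helv.*, 2014.

[8] J. Matz and N. Templier, "Sato–Tate equidistribution for families of Hecke–Maass forms on SL(n,R)/SO(n)," *Algebra Number Theory*, 2021.

[9] M. Frączyk, A. Gorodnik and A. Nevo, "Automorphic density estimates and optimal Diophantine exponents," preprint, 2024.

[10] P. Sarnak and X. Xue, "Bounds for multiplicities of automorphic representations," *Duke Math. J.*, 1991.

[11] V. Blomer, "Density theorems for GL(n)," *Invent. Math.*, 2023.

[12] E. Assing and V. Blomer, "The density conjecture for principal congruence subgroups," *Duke Math. J.*, 2024.

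[13] E. Assing, V. Blomer and P. Nelson, "Local analysis of the Kuznetsov formula and the density conjecture," preprint, 2024.

[14] M. Frączyk, G. Harcos, P. Maga and D. Milićević, "The density hypothesis for horizontal families of lattices," arXiv:2007.13961.

[15] K. Golubev and A. Kamber, "On Sarnak's density conjecture and its applications," arXiv:2004.00373.

[16] C. Lutsko, "Spherical density for real semisimple groups," arXiv:2610.00298.

[17] A. Eskin, S. Mozes and N. Shah, "Unipotent flows and counting lattice points on homogeneous varieties," *Ann. of Math.*, 1996.

[18] T. Browning, F. Gundlach and W. Sawin, "Counting matrices with given characteristic polynomial," arXiv:2610.18226.

[19] I. G. Macdonald, *Symmetric Functions and Hall Polynomials*, 2nd ed., Oxford, 1995.

[20] M. Cowling, U. Haagerup and R. Howe, "Almost $L^2$ matrix coefficients," *J. Reine Angew. Math.*, 1988.

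[21] L. Clozel, H. Oh and E. Ullmo, "Hecke operators and equidistribution of Hecke points," *Invent. Math.*, 2001.

[22] H. Kraft and C. Procesi, "Closures of conjugacy classes of matrices are normal," *Invent. Math.*, 1979.

[23] A. Weil, *Adeles and Algebraic Groups*, Birkhäuser, 1982.

[24] J. Oesterlé, "Réduction modulo $p^n$ des sous-ensembles analytiques fermés de $\mathbb Z_p^N$," *Invent. Math.*, 1982.

[25] A. Knutson, "Frobenius splitting, point-counting, and degeneration," arXiv:0911.4941.
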